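\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title{Lenses and Pairwise Intersecting Pseudo-circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take $n$ simple closed curves in the plane, any two of which cross exactly twice. Such curves are called pairwise intersecting pseudo-circles. A lens consists of two arcs, on two different curves, with the same endpoints. Agarwal, Nevo, Pach, Pinchasi, Sharir, and Smorodinsky proved that a set of pairwise nonoverlapping lenses has size $O(n^{4/3})$, and conjectured that the correct bound is linear or near-linear.

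We prove the near-linear bound $n(\log n)^{2+o(1)}$, and we show that a linear bound is false: ordinary circles can form $\frac12 n\log_2 n$ nonoverlapping lenses. Up to constant factors, the same bounds hold for the number of cuts needed to turn the curves into pseudo-segments. It follows that pairwise intersecting pseudo-circles satisfy the Szemer\'edi--Trotter bound, up to a polylogarithmic factor in the term linear in $n$.
\end{abstract}

\maketitle

\section{Introduction}

Many results on arrangements of lines use only the fact that two lines meet at most once. Sz\'ekely's proof \cite{szekely} of the Szemer\'edi--Trotter theorem \cite{ST} is a standard example. To apply such arguments to circles, one first cuts the circles into \emph{pseudo-segments}, that is, arcs any two of which share at most one point. The resulting bounds depend on how many cuts are needed. This method was introduced by Tamaki and Tokuyama \cite{TT} and was applied to incidences by Aronov and Sharir \cite{AS}.

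Let $\cC$ be a family of $n$ \emph{pseudo-circles}: simple closed curves, any two of which meet at most twice. When two curves cross, an arc of the first and an arc of the second joining the two crossing points form a \emph{lens}. Two lenses \emph{overlap} if they share a subarc. Write $\nu(\cC)$ for the largest number of pairwise nonoverlapping lenses, and $\chi(\cC)$ for the least number of cuts that turn $\cC$ into pseudo-segments. Every lens has to be cut, and in fact $\chi(\cC)=\Theta(n+\nu(\cC))$.

For arbitrary pseudo-circles, Marcus and Tardos \cite{MT} proved $\nu(\cC)=O(n^{3/2}\log n)$, and Janzer, Janzer, Methuku, and Tardos \cite{JJMT} removed the logarithm. No bound for arbitrary families can go below $n^{4/3}$, because incidences between points and lines can be turned into lenses between small and large circles \cite{TT,ANPPSS}. In that construction many pairs of circles are disjoint.

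We call $\cC$ \emph{pairwise intersecting} if any two of its curves cross exactly twice. Gr\"unbaum \cite{grunbaum} conjectured that a simple arrangement of this kind has at most $2n-2$ \emph{empty} lenses, meaning lenses that bound a face. A linear bound was obtained for circles by Alon, Last, Pinchasi, and Sharir \cite{ALPS}, and for pseudo-circles by Agarwal, Nevo, Pach, Pinchasi, Sharir, and Smorodinsky \cite{ANPPSS}. The bound $2n-2$ was proved by Ackerman, Dam\'asdi, Keszegh, Pinchasi, and Raffay \cite{ADKPR}.

For cutting, one must also count lenses that are crossed by other curves. Agarwal et al.\ \cite{ANPPSS} showed that pairwise intersecting families satisfy $\nu(\cC)=O(n^{4/3})$, and conjectured that the correct bound is $O(n)$ or near-linear. To our knowledge, their exponent $4/3$ has not been improved. We prove the near-linear form of the conjecture and disprove the linear form.

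\begin{thm}\label{thm:main1}
Every family $\cC$ of $n$ pairwise intersecting pseudo-circles satisfies
\[
\nu(\cC)\le n(\log n)^{2+o(1)}
\qquad\text{and}\qquad
\chi(\cC)\le n(\log n)^{2+o(1)}.
\]
There are families of $n$ pairwise intersecting circles for which both quantities are $\Omega(n\log n)$.
\end{thm}

One consequence is that $m$ points and $n$ pairwise intersecting pseudo-circles have
\[
O\bigl(m^{2/3}n^{2/3}+m\bigr)+n(\log n)^{2+o(1)}
\]
incidences. With the cutting bound of \cite{ANPPSS}, the same argument gives $O(n^{4/3})$ for the last term. The new estimate is optimal up to a constant factor whenever $m\ge n^{1/2}(\log n)^4$.

We do not determine the exact power of the logarithm in Theorem~\ref{thm:main1}. It remains open whether $O(n\log n)$ cuts always suffice.

The linear bound on empty lenses in \cite{ANPPSS} rests on a planarity theorem, proved by a parity argument of Hanani--Tutte type. We also use parity, but we apply it to lenses that need not be empty. We show that each curve can spoil the argument for at most two lenses on any other curve. If the graph of lenses were dense, a randomly routed copy of $K_{3,3}$ would avoid all of these failures, which is impossible. Random routing was used in a similar way for crossing numbers and string graphs by Kolman and Matou\v{s}ek \cite{KM} and by Matou\v{s}ek \cite{matousek}, building on Leighton and Rao \cite{LR}.

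Section~\ref{sec:setup} defines the lens graph and collects the facts about crossings that we need. Section~\ref{sec:circles} gives the construction for circles. Section~\ref{sec:upper} proves the parity identity and the routing estimate, and then deduces the upper bound and the incidence theorem.

\section{Pseudo-circles and the lens graph}\label{sec:setup}

From now on, $\cC$ is a family of $n\ge3$ simple closed curves such that any two have exactly two common points and cross at both. Three or more curves may pass through one point. We add a point at infinity to the plane, so that each curve has two \emph{sides}, both of them closed disks in the sphere. Logarithms are natural unless a base is shown.

Two curves $a,b\in\cC$ divide the sphere into four faces. Each face is the intersection of an open side of $a$ with an open side of $b$, and it is bounded by one arc of each curve. The four boundaries are the lenses formed by $a$ and $b$. A set of lenses is \emph{nonoverlapping} if, on every curve, the arcs belonging to these lenses have pairwise disjoint relative interiors.

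A \emph{cut} removes one point from one curve. We let $\chi(\cC)$ be the least number of cuts, at least one on each curve, after which any two of the resulting open arcs share at most one point. The relation between $\chi$ and $\nu$ goes back to \cite{TT}. It follows quickly from a special case of a theorem of Alon \cite{alon}.

\begin{thm}\label{thm:alon}
Let $\mathcal F$ be a finite family of subsets of the line, each a union of two closed intervals. If $\mathcal F$ has no $k+1$ pairwise disjoint members, then some set of at most $8k$ points meets every member of $\mathcal F$.
\end{thm}

\begin{lem}\label{lem:cuts}
We have $\nu(\cC)/2\le\chi(\cC)\le n+8\nu(\cC)$.
\end{lem}

\begin{proof}
A set of cuts with at least one on each curve produces pseudo-segments exactly when every lens has a cut on one of its two closed arcs. A single cut lies on at most two lenses of a nonoverlapping set. This gives the first inequality.

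For the second, cut each curve once, away from the crossing points, and place the $n$ resulting arcs side by side on a line. Each lens that has not been cut becomes a union of two closed intervals. Shorten these intervals slightly at both ends, so that two of the unions meet exactly when the lenses overlap. By Theorem~\ref{thm:alon}, at most $8\nu(\cC)$ further cuts are needed.
\end{proof}

\begin{defn}\label{def:lensgraph}
A \emph{lens graph} of $\cC$ consists of a choice of side $D_a$ for each $a\in\cC$, together with a simple bipartite graph $G$ on the vertex set $\cC=A\sqcup B$, such that for every $a$ the arcs
\[
a\cap D_b,\qquad ab\in E(G),
\]
have pairwise disjoint relative interiors.
\end{defn}

\begin{lem}\label{lem:lensgraph}
There is a lens graph with at least $\nu(\cC)/8$ edges.
\end{lem}

\begin{proof}
Fix a nonoverlapping set of $\nu(\cC)$ lenses. For each curve $a$, choose its side $D_a$ and its class, $A$ or $B$, uniformly and independently. Keep a lens formed by $a$ and $b$ if it is the boundary of $D_a\cap D_b$ and the two curves lie in different classes. Each lens is kept with probability $1/8$, and at most one lens is kept for each pair of curves. The arcs of a kept lens are $a\cap D_b$ and $b\cap D_a$. Hence the kept lenses are the edges of a lens graph, and their expected number is $\nu(\cC)/8$.
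\end{proof}

Fix a lens graph $G$. For each pair of distinct curves $a,c$, adjacent in $G$ or not, choose one of their crossing points $u_{ac}=u_{ca}$. It lies on the boundary of the face $\inte D_a\cap\inte D_c$. Choose a point
\[
m_{ac}=m_{ca}\in \inte D_a\cap\inte D_c
\]
so close to $u_{ac}$ that every disk $D_b$ containing $m_{ac}$ also contains $u_{ac}$. This is possible because the disks are closed and finite in number. We take these points to be distinct for distinct pairs.

\begin{defn}\label{def:obstruct}
A curve $c\notin\{a,b\}$ \emph{obstructs} the edge $ab$ of $G$ if $m_{ac}\in D_b$ or $m_{bc}\in D_a$. Two paths in $G$ are \emph{compatible} if they have no common vertex and no vertex of either path obstructs an edge of the other. We regard an edge as a path of length one.
\end{defn}

Thus two edges $ab$ and $cd$ with four distinct endpoints are compatible exactly when each of the points $m_{ac},m_{ad},m_{bc},m_{bd}$ lies in only two of the disks $D_a,D_b,D_c,D_d$.

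\begin{lem}\label{lem:few}
If $H$ is a subgraph of $G$ with $N$ vertices, then each curve obstructs at most $2N$ edges of $H$.
\end{lem}

\begin{proof}
Fix a curve $c$ and a vertex $a\ne c$ of $H$. If $ab$ is an edge and $m_{ac}\in D_b$, then $u_{ac}\in a\cap D_b$. By Definition~\ref{def:lensgraph}, at most two of these arcs contain the point $u_{ac}$. Now sum over $a$.
\end{proof}

\subsection{Crossing parities}

To distinguish them from paths in a graph, we refer to polygonal paths in the plane as \emph{routes}. A route may intersect itself. Two routes are \emph{transverse} if they meet only in finitely many proper crossings, none at an endpoint. For transverse routes $\alpha$ and $\beta$, write
\[
\langle\alpha,\beta\rangle\in\mathbb F_2
\]
for the parity of the number of crossings, counted with multiplicity. This pairing is symmetric, and it is additive under concatenation.

We use the following classical theorem of van Kampen and Hanani \cite{vankampen,hanani}; see also \cite{tutte}. Two edges are \emph{independent} if they have no common endpoint.

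\begin{thm}\label{thm:vk}
Represent the vertices of $K_5$ or $K_{3,3}$ by distinct points, and each edge by a route joining its endpoints, so that the routes of independent edges are transverse. Then the sum of the crossing parities over all unordered pairs of independent edges is $1$.
\end{thm}

No condition on adjacent edges is needed. A small perturbation puts all the routes in general position without changing any term of the sum.

The next lemma is a standard property of pseudo-disks; see \cite{BPR}.

\begin{lem}\label{lem:even}
Let $x,y\in\cC$ be distinct. Let $\alpha\subset\inte D_x$ be a route with both endpoints outside $D_y$, and let $\beta\subset\inte D_y$ be a route with both endpoints outside $D_x$. If they are transverse, then $\langle\alpha,\beta\rangle=0$.
\end{lem}

\begin{proof}
The sets $\inte D_x\setminus D_y$ and $\inte D_y\setminus D_x$ are faces of $x\cup y$, so they are open and connected. Close up $\alpha$ by a route in the first set, and close up $\beta$ by a route in the second. This creates no new crossings between them. Two transverse closed curves in the plane cross an even number of times.
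\end{proof}

\section{The case of circles}\label{sec:circles}

We begin with the lower bound. The circles are indexed by the vertices of a hypercube, and each edge of the hypercube gives a lens.

\begin{prop}\label{prop:lower}
For every $k\ge2$ there are $2^k$ pairwise intersecting circles with $k2^{k-1}$ nonoverlapping lenses.
\end{prop}

\begin{proof}
Let $\theta=\pi/(2k)$, and let $e_j$ be the unit vector with argument $2\pi j/k$, for $1\le j\le k$. Choose $q>2$ so large that
\[
\Bigl(1+\frac1{q-1}\Bigr)\cos\theta<1-\frac1{q-1}.
\]
For $\varepsilon\in\{0,1\}^k$, take the circle with center and radius
\[
p_\varepsilon=\sum_{j=1}^k\varepsilon_jq^je_j,
\qquad
r_\varepsilon=R+\cos\theta\sum_{j=1}^k\varepsilon_jq^j,
\]
where $R$ is large. If $j$ is the largest index at which $\varepsilon$ and $\varepsilon'$ differ, then
\[
|r_\varepsilon-r_{\varepsilon'}|
\le q^j\Bigl(1+\frac1{q-1}\Bigr)\cos\theta
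<q^j\Bigl(1-\frac1{q-1}\Bigr)
\le|p_\varepsilon-p_{\varepsilon'}|.
\]
For large $R$ we also have $|p_\varepsilon-p_{\varepsilon'}|<r_\varepsilon+r_{\varepsilon'}$. Hence any two of the circles cross twice.

Now consider an edge of the hypercube in direction $j$, and put $\delta=q^j$. One of its two circles, $a$, has some center $p$ and radius $r$. The other, $b$, has center $p+\delta e_j$ and radius $r'=r+\delta\cos\theta$. Take the lens formed by the arc of $a$ outside $b$ and the arc of $b$ inside $a$. Let $v$ be a unit vector. Expanding squared distances shows that $p+rv$ lies on the first arc exactly when
\[
-v\cdot e_j\ge\cos\theta-\frac{\delta\sin^2\theta}{2r},
\]
and that $p+\delta e_j+r'v$ lies on the second arc exactly when
\[
-v\cdot e_j\ge\cos\theta+\frac{\delta\sin^2\theta}{2r'}.
\]
For large $R$, either inequality forces the angle between $v$ and $-e_j$ to be less than $2\theta=\pi/k$. These ranges of directions are disjoint for distinct $j$. Each circle lies on one hypercube edge in each direction, so the $k2^{k-1}$ lenses are nonoverlapping.
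\end{proof}

If $2^{k-1}<n\le 2^k$, keep $n$ of these circles, including all those with $\varepsilon_k=0$. They form at least $(k-1)2^{k-2}=\Omega(n\log n)$ nonoverlapping lenses. Together with Lemma~\ref{lem:cuts}, this proves the lower bounds in Theorem~\ref{thm:main1}.

\section{The case of pseudo-circles}\label{sec:upper}

We return to an arbitrary family $\cC$ with a lens graph $G$. We first show that $G$ contains no copy of $K_{3,3}$ whose independent edges are replaced by compatible paths. We then show that a dense lens graph would contain one.

Choose a point $o_x\in\inte D_x$ for each $x\in\cC$, and one further point $o$. For all distinct $x,y\in\cC$, choose the following routes starting at $o_x$:
\begin{itemize}
\item a route $\alpha_{xy}\subset\inte D_x$ ending at $m_{xy}$;
\item a route $\lambda_{xy}\subset\inte D_x$ ending at a point outside $D_y$;
\item a route $\rho_x$ ending at $o$.
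\end{itemize}
We make these choices generically. Then routes with different first indices are transverse, except that $\alpha_{xy}$ and $\alpha_{yx}$ share the endpoint $m_{xy}$, and the routes $\rho_x$ share the endpoint $o$. Let $\pi_{xy}=\pi_{yx}$ be the route between $o_x$ and $o_y$ obtained by joining $\alpha_{xy}$ and $\alpha_{yx}$.

\begin{lem}\label{lem:identity}
There is a function $s(e,z)\in\mathbb F_2$, defined for edges $e$ of $G$ and curves $z\notin e$, such that any two compatible edges $ab$ and $cd$ satisfy
\begin{equation}\label{eq:identity}
\langle\pi_{ab},\pi_{cd}\rangle
=s(ab,c)+s(ab,d)+s(cd,a)+s(cd,b).
\end{equation}
\end{lem}

\begin{proof}
For distinct curves $x,y,z$, set
\begin{align*}
g(xy)&=\langle\lambda_{xy},\lambda_{yx}\rangle,\\
h(x;yz)&=\langle\lambda_{xy},\alpha_{yz}\rangle+\langle\lambda_{xz},\alpha_{zy}\rangle,\\
t(xyz)&=\langle\rho_x,\pi_{yz}\rangle+\langle\rho_y,\pi_{xz}\rangle+\langle\rho_z,\pi_{xy}\rangle.
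\end{align*}
The functions $g$ and $t$ are symmetric, and $h(x;yz)=h(x;zy)$. Apply Theorem~\ref{thm:vk} to the copy of $K_5$ on the points $o_a,o_b,o_c,o_d,o$. It gives
\begin{equation}\label{eq:K5}
\begin{aligned}
&\langle\pi_{ab},\pi_{cd}\rangle+\langle\pi_{ac},\pi_{bd}\rangle+\langle\pi_{ad},\pi_{bc}\rangle\\
&\qquad=1+t(abc)+t(abd)+t(acd)+t(bcd).
\end{aligned}
\end{equation}

We evaluate the second and third terms on the left. Let $\{xx',yy'\}$ be either $\{ac,bd\}$ or $\{ad,bc\}$. Compatibility gives $m_{xx'}\notin D_y$ and $m_{yy'}\notin D_x$. Joining $\lambda_{xy}$ to $\alpha_{xx'}$ at $o_x$ therefore gives a route in $\inte D_x$ with both endpoints outside $D_y$. Likewise, joining $\lambda_{yx}$ to $\alpha_{yy'}$ gives a route in $\inte D_y$ with both endpoints outside $D_x$. By Lemma~\ref{lem:even},
\[
\langle\alpha_{xx'},\alpha_{yy'}\rangle
=\langle\lambda_{xy},\alpha_{yy'}\rangle+\langle\lambda_{yx},\alpha_{xx'}\rangle+g(xy).
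\]
The same holds after exchanging $x$ with $x'$, or $y$ with $y'$, or both. Adding the four equations gives
\begin{align*}
\langle\pi_{xx'},\pi_{yy'}\rangle
={}&h(x;yy')+h(x';yy')+h(y;xx')+h(y';xx')\\
&+g(xy)+g(xy')+g(x'y)+g(x'y').
\end{align*}
Substitute this into \eqref{eq:K5} for both pairings. The terms $g(ab)$ and $g(cd)$ occur twice and cancel, leaving
\begin{equation}\label{eq:expanded}
\begin{aligned}
\langle\pi_{ab},\pi_{cd}\rangle
={}&\bigl(t(abc)+h(a;bc)+h(b;ac)\bigr)\\
&+\bigl(t(abd)+h(a;bd)+h(b;ad)\bigr)\\
&+\bigl(t(acd)+h(c;ad)+h(d;ac)\bigr)\\
&+\bigl(t(bcd)+h(c;bd)+h(d;bc)\bigr)\\
&+1+g(ac)+g(ad)+g(bc)+g(bd).
\end{aligned}
\end{equation}

It remains to absorb the last line. Choose $\kappa(x,y)\in\mathbb F_2$, for ordered pairs of distinct curves, so that
\[
\kappa(x,y)+\kappa(y,x)=
\begin{cases}
g(xy)+1,& x,y\in A,\\
g(xy),&\text{otherwise}.
\end{cases}
\]
Since $G$ is bipartite, exactly one of the pairs $ac,ad,bc,bd$ is contained in $A$. The last line of \eqref{eq:expanded} is thus the sum of $\kappa(x,y)+\kappa(y,x)$ over $x\in\{a,b\}$ and $y\in\{c,d\}$. Hence \eqref{eq:identity} holds with
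\[
s(xy,z)=t(xyz)+h(x;yz)+h(y;xz)+\kappa(x,z)+\kappa(y,z).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:K33}
Let $x_1,x_2,x_3,y_1,y_2,y_3$ be vertices of $G$, and let $P_{ij}$ be a path in $G$ from $x_i$ to $y_j$, for $1\le i,j\le3$. Then there are $i\ne i'$ and $j\ne j'$ such that $P_{ij}$ and $P_{i'j'}$ are not compatible.
\end{prop}

\begin{proof}
Suppose that all such pairs are compatible. Any two of the six listed vertices lie on two vertex-disjoint paths, so the six are distinct. Let $\Pi_{ij}$ be the concatenation of the routes $\pi_e$ along $P_{ij}$. For a curve $z$ not on $P_{ij}$, put
\[
S_{ij}(z)=\sum_{e\in E(P_{ij})}s(e,z).
\]
For $i\ne i'$ and $j\ne j'$, the routes $\Pi_{ij}$ and $\Pi_{i'j'}$ are transverse. Sum \eqref{eq:identity} over all edges of $P_{ij}$ and all edges of $P_{i'j'}$. The contributions of the interior vertices of the two paths cancel, and we obtain
\[
\langle\Pi_{ij},\Pi_{i'j'}\rangle
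=S_{ij}(x_{i'})+S_{ij}(y_{j'})+S_{i'j'}(x_i)+S_{i'j'}(y_j).
\]
Now sum over the $18$ unordered pairs of independent edges of $K_{3,3}$. Each term $S_{ij}(x_{i'})$ occurs twice, once for each $j'\ne j$. Similarly, each term $S_{ij}(y_{j'})$ occurs twice. The total is therefore $0$, which contradicts Theorem~\ref{thm:vk}.
\end{proof}

\begin{remark}
Suppose that no three curves pass through a common point. Then an edge of $G$ whose lens is empty is not obstructed by any curve. By Proposition~\ref{prop:K33}, these edges form a graph with no subdivision of $K_{3,3}$. This recovers the linear bound of \cite{ANPPSS} on empty lenses in simple arrangements.
\end{remark}

We next find a subgraph of $G$ in which random pairs of vertices can be joined by paths that use each edge with small probability. This part of the argument involves no geometry.

\begin{defn}
Let $H$ be a simple graph with $N\ge2$ vertices and $M\ge1$ edges, and put
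\[
\gamma(H)=\frac{M}{N\log N}.
\]
We call $H$ \emph{extremal} if every nonempty set $S$ of vertices spans at most $\gamma(H)|S|\log|S|$ edges.
\end{defn}

Suppose that the vertices of an extremal graph $H$ are partitioned into nonempty sets $V_i$. Subtracting the edges inside the parts, we see that the number of edges between different parts is at least
\begin{equation}\label{eq:partition}
\gamma(H)\Bigl(N\log N-\sum_i|V_i|\log|V_i|\Bigr)
=\gamma(H)\sum_i|V_i|\log\frac{N}{|V_i|}.
\end{equation}
In particular, $H$ is connected.

For $N\ge16$, set
\[
L=\log N,\qquad J=\bigl\lceil\sqrt{\log L}\,\bigr\rceil,\qquad T=L^{1/J},\qquad
\ell(N)=6L\,(3^JJT+1).
\]
Since $T\le e^J$, we have
\begin{equation}\label{eq:ell}
\ell(N)\le(\log N)\,e^{O(\sqrt{\log\log N})}.
\end{equation}
The next lemma is a flow--cut estimate in the style of \cite{LR}. Its proof uses the random partition of Calinescu, Karloff, and Rabani \cite{CKR}. The sequence of scales, which saves almost a full logarithm, follows an idea from the flow-expander decomposition of Bansal, Jambulapati, and Saranurak \cite{BJS}.

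\begin{lem}\label{lem:distance}
Let $H$ be extremal, with $N\ge16$ vertices and $M$ edges. Give its edges nonnegative lengths $w(e)$ with sum $M$. Then the shortest-path distance satisfies
\[
\frac1{N^2}\sum_{x,y\in V(H)}\dist(x,y)\le\ell(N).
\]
\end{lem}

\begin{proof}
Write $B(v,r)$ for the set of vertices at distance at most $r$ from $v$. For $0\le j\le J$, put
\[
\sigma_j=L/T^j,\qquad r_j=3^{j+1}JTL.
\]
Thus $\sigma_0=L$ and $\sigma_j\ge\sigma_J=1$. Call a vertex $v$ \emph{$j$-good} if $|B(v,r_j)|\ge Ne^{-\sigma_j}$. Every vertex is $0$-good. We claim that some vertex is $J$-good.

Suppose not. Then, for some $j<J$, the set $U$ of vertices that are $j$-good but not $(j+1)$-good has at least $N/J$ elements. Put $r=r_j$, and let $Z$ be a maximal subset of $U$ whose pairwise distances exceed $2r$. The balls $B(z,r)$, $z\in Z$, are disjoint, so $|Z|\le e^{\sigma_j}$. Every vertex of $U$ is within distance $2r$ of $Z$.

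Choose a radius $\tau$ uniformly from $[2r,3r]$ and, independently, a uniformly random ordering of $Z$. Assign each vertex to the first $z\in Z$ within distance $\tau$ of it, if there is one. The vertices assigned to the same $z$ form a part, and the unassigned vertices form one further part.

Fix an edge $uv$. List $Z$ as $z_1,z_2,\ldots$ in nondecreasing order of distance from the set $\{u,v\}$. If $u$ and $v$ lie in different parts, then the first ball $B(z_i,\tau)$ in the random ordering that meets $\{u,v\}$ contains exactly one of the two vertices. For a given $i$, the ball $B(z_i,\tau)$ contains exactly one of them with probability at most $w(uv)/r$. For any such $\tau$, the balls around $z_1,\ldots,z_i$ all meet $\{u,v\}$, and $z_i$ comes first among these centers with probability $1/i$. Hence $u$ and $v$ are separated with probability at most
\[
\frac{w(uv)}{r}\sum_{i=1}^{|Z|}\frac1i
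\le\frac{w(uv)}{r}(1+\sigma_j)
\le\frac{2\sigma_jw(uv)}{r}.
\]
So some outcome has at most $2\sigma_jM/r$ edges between different parts.

On the other hand, every vertex of $U$ lies in a part contained in $B(z,3r)=B(z,r_{j+1})$ for some $z\in Z$. Since $z$ is not $(j+1)$-good, this part has fewer than $Ne^{-\sigma_{j+1}}$ vertices. By \eqref{eq:partition}, the number of edges between different parts is at least
\[
\gamma(H)\,|U|\,\sigma_{j+1}
\ge\frac{M}{NL}\cdot\frac NJ\cdot\frac{\sigma_j}{T}
=\frac{\sigma_jM}{JTL}.
\]
Comparing the two bounds gives $r\le2JTL$, contrary to $r\ge3JTL$. This proves the claim.

Let $S$ be the ball of radius $r_J$ around a $J$-good vertex, so that $|S|\ge N/e$. For $t\ge0$, let $W_t$ be the set of vertices at distance greater than $t$ from $S$. If $W_t$ is nonempty, then $\log(N/|W_t|)\ge-\log(1-1/e)>1/3$. By \eqref{eq:partition}, at least $\gamma(H)|W_t|/3$ edges leave $W_t$. An edge $uv$ leaves $W_t$ only for $t$ in an interval of length at most $w(uv)$. Integrating over $t$ gives
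\[
M\ge\frac{\gamma(H)}{3}\sum_{v\in V(H)}\dist(v,S).
\]
The average distance to $S$ is therefore at most $3L$. By the triangle inequality, the average distance between two vertices is at most $2r_J+6L=\ell(N)$.
\end{proof}

\begin{prop}\label{prop:routing}
Let $H$ be extremal, with $N\ge16$ vertices and $M$ edges. For each ordered pair of vertices $(x,y)$ there is a random path $P(x,y)$ from $x$ to $y$, with the following property. If $X$ and $Y$ are independent uniformly random vertices, then every edge of $H$ lies on $P(X,Y)$ with probability at most $\ell(N)/M$.
\end{prop}

\begin{proof}
Consider the following finite zero-sum game. The first player chooses a path for each ordered pair of vertices, the path for $(x,x)$ having no edges. The second player chooses an edge, and receives the fraction of the $N^2$ paths that contain it.

Suppose that the second player chooses each edge $e$ with probability $p(e)$. Give $e$ the length $Mp(e)$, and let the first player choose shortest paths. By Lemma~\ref{lem:distance}, the expected payoff is at most $\ell(N)/M$. By the minimax theorem, the first player has a mixed strategy whose expected payoff is at most $\ell(N)/M$ against every edge. Let $P(x,y)$ be the random path that this strategy assigns to $(x,y)$.
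\end{proof}

We can now prove the upper bound of Theorem~\ref{thm:main1} in an explicit form.

\begin{thm}\label{thm:main}
There is an absolute constant $K$ such that every family $\cC$ of $n\ge3$ pairwise intersecting pseudo-circles satisfies
\[
\max\{\nu(\cC),\chi(\cC)\}\le K\,n(\log n)^2\,e^{K\sqrt{\log\log n}}.
\]
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:cuts} and~\ref{lem:lensgraph}, it is enough to prove a bound of this form for the number of edges of a lens graph $G$. We may assume that $G$ has an edge. Choose a subgraph $H$ with at least two vertices that maximizes $\gamma(H)$. Then $H$ is extremal, and
\begin{equation}\label{eq:GH}
|E(G)|\le\gamma(H)\,n\log n.
\end{equation}
Let $H$ have $N$ vertices and $M$ edges. If $N<16$, then $\gamma(H)=O(1)$ and we are done. Assume that $N\ge16$, and put $\ell=\ell(N)\ge1$.

Let $P=P(X,Y)$ be the random path of Proposition~\ref{prop:routing}. Its expected number of edges is at most $\ell$, so its expected number of vertices is at most $2\ell$. Fix a vertex $c$ of $H$. If $P$ contains $c$, then either $X=Y=c$ or $P$ contains one of the at most $N-1$ edges at $c$. Since $M\le N^2$, this has probability at most
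\[
\frac1{N^2}+\frac{(N-1)\ell}{M}\le\frac{N\ell}{M}.
\]
By Lemma~\ref{lem:few}, the probability that $c$ obstructs an edge of $P$ is at most $2N\ell/M$. Consequently, if $Q$ is an independent copy of $P$, then
\begin{equation}\label{eq:bad}
\Pr\bigl[\text{a vertex of $Q$ lies on $P$ or obstructs an edge of $P$}\bigr]
\le\frac{6N\ell^2}{M}.
\end{equation}

Choose $x_1,x_2,x_3,y_1,y_2,y_3$ independently and uniformly from $V(H)$. Given these vertices, choose nine independent paths $P_{ij}$, with $P_{ij}$ distributed as $P(x_i,y_j)$. When $i\ne i'$ and $j\ne j'$, the paths $P_{ij}$ and $P_{i'j'}$ are independent copies of $P$. There are $36$ such ordered pairs. By Proposition~\ref{prop:K33}, the event in \eqref{eq:bad} always occurs for at least one of them. Hence $1\le216N\ell^2/M$. Using \eqref{eq:ell} and $N\le n$, we obtain
\[
\gamma(H)=\frac{M}{N\log N}\le\frac{216\,\ell^2}{\log N}
\le(\log n)\,e^{O(\sqrt{\log\log n})}.
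\]
Substituting this into \eqref{eq:GH} completes the proof.
\end{proof}

\begin{cor}\label{cor:incidences}
The number of incidences between $m$ points and $n\ge3$ pairwise intersecting pseudo-circles is at most
\[
4m^{2/3}n^{2/3}+4m+2K\,n(\log n)^2\,e^{K\sqrt{\log\log n}}.
\]
\end{cor}

\begin{proof}
We follow \cite{szekely}. Let $I$ be the number of incidences, and cut the curves into $\chi=\chi(\cC)$ open arcs, any two of which share at most one point. At most $\chi$ incidences are lost at the cuts. Along each arc, join consecutive points of the given set. This draws a simple graph with $m$ vertices and $E\ge I-2\chi$ edges. It has fewer than $n^2$ crossings, counted over pairs of edges.

By the crossing lemma \cite{ACNS,leighton}, in the form given in \cite{szekely,AZ}, a drawing of a simple graph with $m$ vertices and $E\ge4m$ edges has at least a constant times $E^3/m^2$ crossings, and the constant may be taken to be $1/64$ \cite{AZ}. Thus $E\le4m+4m^{2/3}n^{2/3}$, and the result follows from Theorem~\ref{thm:main}.
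\end{proof}

For $m\ge n^{1/2}(\log n)^4$, the bound in Corollary~\ref{cor:incidences} is $O(m^{2/3}n^{2/3}+m)$. This order is attained. Take an extremal configuration of points and lines for the Szemer\'edi--Trotter theorem, apply a projective map so that no two lines are parallel, and invert about a generic point. The lines become pairwise intersecting circles, and all incidences are preserved.

\end{document}
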